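# Cyclic rotation of the top positroid variety: exact order on cohomology, a circle action, and P = W

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix $0<k<n$ and put $d=\gcd(k,n)$. Let $\Pi\subset \mathrm{Gr}(k,n)$ be the locus where the $n$ cyclically consecutive Plücker coordinates $p_r$ are nonzero. The torus $T=\mathbb G_m^n/\mathbb G_m$ acts on $\Pi$, and so does the rotation $\rho$ that moves column $j$ to column $j+1$.

If $d=1$, then $T$ acts freely and $X=\Pi/T$ is a smooth affine variety of dimension $2\delta=(k-1)(n-k-1)$. In this case let $J$ be the compactified Jacobian of the rational projective curve whose only singularity is $y^k=x^{n-k}$.

### Previous results

- Galashin and Lam [GL] computed the mixed Hodge polynomial of $X$.
- Yost-Wolff [YW, Theorem 1.1] proved that $\rho$ acts trivially on $H_c^*(X,\mathbb Q_\ell)$ when $d=1$ and the characteristic is prime to $\ell n$. His proof counts fixed points and uses the Betti numbers from [GL]. Mizuno [Mi] has since determined the fixed points of rotation in all Lie types.
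- Following [STZ, STWZ], Galashin and Lam conjectured that $X$ deformation retracts onto $J$, matching the weight and perverse filtrations [GL, Conjecture 1.21]. A $\rho$-equivariant retraction is suggested in [YW, §2.1].
- Bezrukavnikov, Boixeda Alvarez, McBreen and Yun [BBMY] related the cohomology of homogeneous affine Springer fibres to that of moduli of irregular connections. They conjectured that their Riemann–Hilbert map is an isomorphism.
- Oblomkov and Yun [OY] described the ring $H^*(J,\mathbb Q)$ and its perverse filtration. This was recently refined in [MD].

### New results

Work over an algebraically closed field of any characteristic. The coefficient ring $\Lambda$ is $\mathbb Z_\ell$ or $\mathbb Q_\ell$, with $\ell$ invertible in the field. Over $\mathbb C$ it may also be $\mathbb Z$ or $\mathbb Q$.

**Theorem A.** *For all $0<k<n$, the rotation $\rho$ acts on $H^*_T(\Pi,\Lambda)$ with order exactly $\gcd(k,n)$.*

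For $d=1$, Poincaré duality recovers [YW, Theorem 1.1]. Theorem A removes the hypotheses on $d$ and on the characteristic, holds integrally, and does not use [GL].

It comes from a statement about all positive braids in all Lie types. Let $G$ be a connected reductive group and $\pi$ the full twist in its braid group. For a positive braid $\alpha$, let $Y(\alpha)$ be the variety of closed chains of flags of type $\alpha$, defined in §2.

**Theorem B.** *For every positive braid $\beta$, the rotation $Y(\pi\beta)\to Y(\beta\pi)=Y(\pi\beta)$ acts trivially on $H_G^*(Y(\pi\beta),\Lambda)$. In particular, suppose $\gamma$ is positive, $\gamma^h=\pi$ and $n\ge h$. Then rotation by one factor $\gamma$ acts on $H_G^*(Y(\gamma^n),\Lambda)$ with order dividing $\gcd(h,n)$.*

In the coprime case we prove a statement about the space itself, which includes the Galashin–Lam conjecture in equivariant form.

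**Theorem C.** *Let $d=1$ and work over $\mathbb C$.*

1. *There is a smooth action of the circle $S^1$ on $X$ in which $e^{2\pi i/n}$ acts as $\rho^k$. Hence $\rho$ belongs to this circle action and is isotopic to the identity.*
2. *There is an $S^1$-equivariant topological embedding $J\hookrightarrow X$ and an $S^1$-equivariant strong deformation retraction $r:X\to J$. The circle acts on $J$ by scaling the curve.*
3. *If $W$ is the weight filtration and $P$ the perverse filtration, then*
$$W_{2j}H^*(X,\mathbb Q)=W_{2j+1}H^*(X,\mathbb Q)=r^*P_jH^*(J,\mathbb Q)\quad\text{for all }j.$$

Part (3) concerns ordinary cohomology, since $r$ is not proper in general. Because $J$ is homeomorphic to a variety paved by affine spaces [OY, §2.3], part (2) also shows that $H^*(X,\mathbb Z)$ is torsion-free. To my knowledge Theorems A–C are new in this generality.

**Sources of ideas.** Theorem B uses the Serre duality property of the full twist [BBM, GHMN], in a way modelled on Ng and Schauenburg's generalized Frobenius–Schur indicators. The family in §4 is a variant of the Hodge moduli space of [BBMY], and trivializing it by a torus action goes back to Simpson. The description of Stokes data by configurations of lines goes back to Sibuya in rank two; see [STWZ] for positroids. Section 7 adapts Shende's computation of weights [Sh] and the standard reduction of P = W to one inclusion.

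## 2. Proof of Theorem B

Let $\mathcal B$ be the flag variety of $G$ and $N=\dim\mathcal B$. For a positive braid $\beta=s_1\cdots s_m$, let $O(\beta)$ be the variety of chains $(B_0,\dots,B_m)$ with $B_{i-1},B_i$ in relative position $s_i$. As a variety over $\mathcal B^2$, it depends only on $\beta$, up to canonical isomorphisms compatible with concatenation [De2].

Let $Y(\beta)\subset O(\beta)$ be the locus $B_0=B_m$. Moving the base point of a closed chain gives the *rotation* $Y(\alpha\beta)\to Y(\beta\alpha)$.

The full twist $\pi$ is the square of the positive lift of $w_0$, and it is central. A point of $Y(\pi\beta)$ is a chain in $O(\beta)$ together with a flag opposite to both its ends. So $Y(\pi\beta)$ is a nonempty open subset of $O(\beta)\times\mathcal B$, and is smooth.

Let $\mathcal H=D^b_G(\mathcal B^2,\Lambda)$. We ignore Tate twists. Convolution is
$$A*A'=p_{13*}\,e^*(A\boxtimes A'),\qquad e(B_0,B_1,B_2)=(B_0,B_1,B_1,B_2).$$
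The unit is $\mathbf 1=\iota_*\Lambda$, where $\iota:\mathcal B\to\mathcal B^2$ is the diagonal, and $\mathrm{End}(\mathbf 1)=\Lambda$.

Let $\Delta_\beta$ be the $!$-pushforward of the constant sheaf on $O(\beta)$. Then $\Delta_\alpha*\Delta_\beta=\Delta_{\alpha\beta}$. Each $\Delta_\beta$ is invertible, since the inverse of $\Delta_s$ is a shift of the corresponding $*$-pushforward [BBM; Ac, Ch. 7].

With $p:\mathcal B\to\mathrm{pt}$, define functors $\mathcal H\to D^b_G(\mathrm{pt})$ by
$$\tau=p_*\iota^*,\qquad \tau'=p_*\iota^!.$$
All natural isomorphisms below are isomorphisms of triangulated functors in each variable, so they commute with shifts.

**Lemma 2.1.** *There are natural isomorphisms*
$$R_{A,A'}:\tau(A*A')\to\tau(A'*A),\qquad R'_{A,A'}:\tau'(A*A')\to\tau'(A'*A).$$
*Under $\tau(\Delta_\beta)=R\Gamma_c(Y(\beta))$, the map $R_{\Delta_\alpha,\Delta_\beta}$ is induced by rotation.*

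*Proof.* Put $m(B_0,B_1)=(B_0,B_1,B_1,B_0)$. The map $e$ is transverse to the $G\times G$-orbits, so $e^*\cong e^![2N]$ on equivariant complexes. Base change gives
$$\tau(A*A')\cong R\Gamma(\mathcal B^2,m^*(A\boxtimes A')),\qquad \tau'(A*A')\cong R\Gamma(\mathcal B^2,m^!(A\boxtimes A'))[2N].$$
Exchanging the two coordinates of $\mathcal B^2$ exchanges $A$ and $A'$ in both formulas. On closed chains, this exchange moves the base point from $B_0$ to $B_1$. ∎

**Lemma 2.2.** *There is a natural isomorphism $\tau(\Delta_\pi*F)\cong\tau'(F)[-2N]$.*

*Proof.* Fix opposite Borel subgroups $B=T_GU$ and $B^-$. We have $D^b_G(\mathcal B)=D^b_B(\mathrm{pt})$, and restriction to $D^b_{T_G}(\mathrm{pt})$ is fully faithful. It therefore suffices to compare $\iota^*(\Delta_\pi*F)$ and $\iota^!F$ in the latter category.

Let $F_B=F|_{\mathcal B\times\{B\}}$. Then $\iota^!F$ is the costalk of $F_B$ at $B$. By base change, $\iota^*(\Delta_\pi*F)$ is the compactly supported cohomology of
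$$\{(B',B''):B'\text{ is opposite to both }B\text{ and }B''\},$$
with coefficients pulled back from $F_B$ along $B''$.

The group $U$ acts simply transitively on the choices of $B'$. So this variety is $U\times\Omega$, where $\Omega$ is the cell of flags opposite to $B^-$. By equivariance the coefficient complex is $\Lambda\boxtimes F_B|_\Omega$. We obtain $R\Gamma_c(\Omega,F_B)[-2N]$.

A cocharacter of $T_G$ contracts $\Omega$ to $B$. By the contraction lemma for equivariant complexes [Br], the adjunction map from the costalk at $B$ to $R\Gamma_c(\Omega,F_B)$ is an isomorphism. ∎

For $S\in D^b_G(\mathrm{pt})$, put $\mathsf h(S)=\bigoplus_i\mathrm{Hom}(S,\Lambda[i])$.

**Lemma 2.3.** *Let $C\in\mathcal H$ be invertible. A shift-compatible automorphism of the functor $F\mapsto\tau(C*F)$ acts on all the groups $\mathsf h(\tau(C*F))$ by a single scalar in $\Lambda^\times$.*

*Proof.* Since $p$ is smooth and proper,
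$$\mathrm{Hom}(\tau(C*F),\Lambda)=\mathrm{Hom}(C*F,\mathbf 1[2N])=\mathrm{Hom}(F,C^{-1}[2N]).$$
By Yoneda's lemma, an automorphism of this functor of $F$ is an element of $\mathrm{Aut}(C^{-1})=\Lambda^\times$. Replacing $F$ by its shifts gives the same scalar in every degree. ∎

*Proof of Theorem B.* Put $C=\Delta_\beta$. Transporting $R'$ through Lemma 2.2 gives natural isomorphisms
$$S_{A,A'}:\tau(\Delta_\pi*A*A')\to\tau(\Delta_\pi*A'*A).$$
Using $\beta\pi=\pi\beta$, we also have
$$U_F:\tau(\Delta_\pi*F*C)\xrightarrow{\ R\ }\tau(C*\Delta_\pi*F)=\tau(\Delta_\pi*C*F).$$

Now $U_FS_{F,C}^{-1}$ is an automorphism of the functor $F\mapsto\tau(\Delta_\pi*C*F)$. Likewise $S_{\mathbf 1,F}$ is an automorphism of $F\mapsto\tau(\Delta_\pi*F)$. By Lemma 2.3, both act on $\mathsf h$ by scalars. Hence so does
$$U_{\mathbf 1}=(U_{\mathbf 1}S_{\mathbf 1,C}^{-1})\,S_{\mathbf 1,C}.$$

By Poincaré duality, $\mathsf h(\tau(\Delta_{\pi\beta}))$ is $H_G^*(Y(\pi\beta))$ up to shift. By Lemma 2.1, $U_{\mathbf 1}$ acts on it as pullback by the rotation. Pullback fixes $1\in H^0_G$, so the scalar is $1$.

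For the last assertion, let $\rho$ be rotation by one factor $\gamma$ and take $\beta=\gamma^{n-h}$. Then $\rho^{n-h}$ acts trivially, and $\rho^n=\mathrm{id}$. ∎

## 3. Proof of Theorem A, and point counts

Let $\mathrm{Conf}$ be the variety of $n$-periodic sequences of lines $(\ell_j)$ in a $k$-dimensional space such that any $k$ consecutive lines are independent. Taking the columns of a matrix gives a rotation-equivariant identification
$$[\Pi/T]=[\mathrm{Conf}/\mathrm{PGL}_k].$$

For two flags $F,F'$, the conditions $F_{r+1}=F_1\oplus F'_r$ for $0\le r<k$ say that their relative position is a standard Coxeter element $c$. Its positive lift satisfies $c^k=\pi$. The flags $F^{(j)}_r=\ell_j\oplus\dots\oplus\ell_{j+r-1}$ therefore identify $\mathrm{Conf}$ with $Y(c^n)$, with inverse $\ell_j=F_1^{(j)}$. By Theorem B, $\rho^d$ acts trivially.

For the lower bound, let $\nu:\mathbb Z/n\to\mathbb Z$ be $d$-periodic with sum zero. Any $k$ consecutive values of $\nu$ sum to zero, so $\prod_r p_r^{\nu(r)}$ is a $T$-invariant unit on $\Pi$. It defines a class in $H^1_T(\Pi,\Lambda)$.

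The divisors $p_r=0$ are distinct and prime, and the residue of this class along the $r$-th one is $\nu(r)$. Thus the lattice $\{\nu\in\mathbb Z^d:\sum\nu_i=0\}$ embeds in $H^1_T$, with $\rho$ acting by cyclic shift. This shift has order $d$. ∎

**Corollary 3.1.** *For any prime power $q$, with Frobenius $\mathrm{Fr}$, the ratio*
$$N_j=|\Pi^{\rho^j\mathrm{Fr}}|\,/\,|T^{\rho^j\mathrm{Fr}}|$$
*depends only on $j \bmod d$. It equals $\frac1{[n]_q}\binom nk_q$ when $j\equiv1\pmod d$.*

*Proof.* Behrend's trace formula [Be] expresses $N_j$ as $q^{\dim[\Pi/T]}$ times the alternating trace of the inverse of $(\rho^j\mathrm{Fr})^*$ on $H_T^*(\Pi,\mathbb Q_\ell)$. The first claim now follows from Theorem A.

We compute $N_1$ as in [YW]. By Lang's theorem, $\rho\mathrm{Fr}$ has $\binom nk_q$ fixed points on the Grassmannian, and each has a matrix with columns $v_{i+1}=\mathrm{Fr}(v_i)$. If $v_{i+m}$ lies in the span of $v_i,\dots,v_{i+m-1}$, then this span is Frobenius-stable. It then contains every column, so $m\ge k$. Thus all the fixed points lie in $\Pi$. Finally, $|T^{\rho\mathrm{Fr}}|=[n]_q$. ∎

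## 4. A family of moduli spaces

From now on we work over $\mathbb C$ with $d=1$. Put $a=k$ and $b=n-k$. We assume $a,b\ge2$, since otherwise $X$ and $J$ are points. We construct a smooth family $\mathcal M\to\mathbb C$ whose fibre over $0$ contains $J$ and whose fibre over $1$ is $X$.

### Operators

Let $K=\mathbb C((t^{-1}))$, $x=t^a$ and $L=\mathbb C((x^{-1}))$. Let $K_j\subset K$ consist of the series of degree at most $j$ in $t$. Let $E=\mathrm{End}_L(K)$, and let $E_j$ consist of the operators raising degree by at most $j$.

Each element of $E_j$ is uniquely $\sum_{i\le j}t^iD_i$, where the $D_i$ are constant diagonal matrices in the basis $1,t,\dots,t^{a-1}$. So $E=K\oplus E'$, where $E'$ is defined by requiring every $D_i$ to be traceless.

Put $\psi=t^b$ and $\partial=d/dx$. The operator $\partial$ has degree $-a$, and $[\partial,t^iD]=\frac ia t^{i-a}D$. Conjugation by $\psi$ shifts the entries of $D$ cyclically by $b$. Since $\gcd(a,b)=1$,
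$$\operatorname{ad}\psi\text{ kills }K\text{ and maps }E'\cap E_j\text{ bijectively onto }E'\cap E_{j+b}.\tag{1}$$

The pro-unipotent group $\mathcal G=1+K_{-1}+E_{-n}$ acts by conjugation on $\hbar\partial+\psi+E_{-a}$ for each $\hbar\in\mathbb C$. Using (1) to remove the $E'$-component one degree at a time, we see that every orbit contains an element
$$\hbar\partial+\psi+f,\qquad f\in K_{-a}.\tag{2}$$

### Triples

A *lattice* is a $\mathbb C[x]$-submodule $M\subset K$ spanned by an $L$-basis of $K$. Gluing $M$ to $K_{a-1}$ at infinity gives a rank $a$ vector bundle $\mathcal E$ on $\mathbb P^1$. A *triple* $(\hbar,M,y)$ consists of $\hbar\in\mathbb C$, a lattice $M$ and an operator $y$ such that
$$\deg\mathcal E=0,\qquad y\in\hbar\partial+\psi+E_{-a},\qquad yM\subset M.$$

For a triple, let $\Gamma(M)\subset\mathbb Z$ be the set of degrees of nonzero elements of $M$. It is bounded below and stable under adding $a$ and $b$. Riemann–Roch gives
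$$\#\{\gamma\in\Gamma(M):\gamma<m\}=m\qquad(m\gg0).\tag{3}$$
Only finitely many sets have these properties. They determine the numbers $h^0(\mathcal E(m))$, so only finitely many bundles $\mathcal E$ occur.

These definitions make sense in families. Let $\mathcal M$ be the stack of triples modulo $\mathcal G$. By formal gluing, it classifies degree zero bundles on $\mathbb P^1$ with a $\mathcal G$-level structure at $\infty$ and an $\hbar$-connection with the prescribed polar part. The group $\mathcal G$ contains a congruence subgroup and the bundles are bounded, so $\mathcal M$ is algebraic of finite type. It carries a universal bundle $\mathcal E$ on $\mathcal M\times\mathbb P^1$.

**Lemma 4.1.** *Let $(\hbar,M,y)$ and $(\hbar,M',y')$ be triples over a field containing $\mathbb C$. If $u\in E_{-1}$ satisfies $uM\subset M'$ and $uy=y'u$, then $u=0$.*

*Proof.* Otherwise $u$ has a leading term $t^jD$ with $j<0$. This term commutes with $\psi$, so $D$ is a nonzero scalar by (1). Hence $\Gamma(M)+j\subset\Gamma(M')$, contradicting (3). ∎

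**Proposition 4.2.** *$\mathcal M$ is a separated algebraic space, and $\hbar:\mathcal M\to\mathbb A^1$ is smooth. In particular, $\mathcal M(\mathbb C)$ is a complex manifold.*

*Proof.* If $g$ stabilizes a triple, Lemma 4.1 applied to $g-1$ gives $g=1$. Since we are in characteristic zero, $\mathcal M$ is an algebraic space.

*Separatedness.* Take two triples over a discrete valuation ring with uniformizer $\varpi$, and an isomorphism $g$ over the fraction field. Choose the least $m\ge0$ with $\varpi^mgM\subset M'$. If $m>0$, the reduction of $\varpi^mg$ is a nonzero element of $E_{-1}$, contradicting Lemma 4.1. So $g$ is integral, and by symmetry so is $g^{-1}$.

*Smoothness.* Let $A'\to A$ be an extension of Artinian local $\mathbb C$-algebras with kernel $\mathbb C\varepsilon$. Take a triple over $A$ and a lift of $\hbar$ to $A'$. Write $(M,y)$ for the reduction of the triple to $\mathbb C$.

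Lift a basis of the lattice, and lift the operator within its prescribed affine space. The failure of the lifted operator to preserve the lifted lattice is a class in $E/\mathrm{End}_{\mathbb C[x]}(M)$. We may change the operator by $\varepsilon E_{-a}$ and the lattice by $1+\varepsilon E$. It therefore suffices to prove
$$E=\mathrm{End}_{\mathbb C[x]}(M)+E_{-a}+[y,E].$$

Under the pairing $\operatorname{Res}\operatorname{tr}(uv)\,dx$, the annihilator of $E_{-a}$ is $E_{-1}$. By Serre duality, the quotient of $E$ by the first two summands is finite-dimensional, with dual $\mathrm{End}_{\mathbb C[x]}(M)\cap E_{-1}$. The operator $\operatorname{ad}y$ is skew for the pairing, because derivatives have no residue. So an element of this dual that annihilates $[y,E]$ commutes with $y$. It vanishes by Lemma 4.1. ∎

### The torus action and the compactified Jacobian

Write $\mathcal M_\hbar$ for the fibres. Put $(\sigma_sf)(t)=f(t/s)$, and let $s\in\mathbb C^*$ act by
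$$s\cdot(\hbar,M,y)=(s^n\hbar,\ \sigma_sM,\ s^b\sigma_sy\sigma_s^{-1}).$$
This multiplies the degree $j$ term of $y$ by $s^{b-j}$.

On $\mathcal M_0$ the operator $y$ is $\mathbb C[x]$-linear. By (2),
$$\det(\eta-y)=\eta^a-x^b+\sum_{ai+bj<ab}c_{ij}x^i\eta^j .$$
Each $c_{ij}$ is a holomorphic function on $\mathcal M_0$ of positive weight $ab-ai-bj$. Let $Z\subset\mathcal M_0$ be their common zero set.

**Lemma 4.3.**

1. *$Z$ is equivariantly homeomorphic to $J$. In particular it is compact and connected.*
2. *For every $m\in\mathcal M$, the limit $\lim_{s\to0}s\cdot m$ exists and lies in $Z$.*
3. *If $[1,\infty)\cdot m$ is relatively compact, then $m\in Z$.*

*Proof.* (1) Let $C=\operatorname{Spec}\mathbb C[t^a,t^b]\cup\{\infty\}$, smooth at $\infty$. Realize $J$ as the irreducible projective variety of rank one torsion-free sheaves $\mathcal F$ on $C$ with $\chi(\mathcal F)=a$.

An identification $\widehat{\mathcal F}_\infty\cong K_{a-1}$ makes $M=H^0(C\setminus\infty,\mathcal F)$ a lattice whose bundle is $x_*\mathcal F$. This gives a triple $(0,M,\psi)$, well defined up to $1+K_{-1}$. The construction works in families and gives an equivariant morphism $J\to\mathcal M_0$.

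At a point of $Z$, the normal form (2) satisfies $(\psi+f)^a=x^b$, so $f=0$. The centralizer of $\psi$ in $\mathcal G$ is $1+K_{-1}$. Hence $J\to Z$ is bijective. It is a homeomorphism because $J$ is compact and $\mathcal M$ is Hausdorff.

(2) For each residue class modulo $a$, choose a monic $m_i\in M$ whose degree $d_i$ is minimal in that class. These elements form a basis of $M$. The vectors $s^{d_i}\sigma_sm_i$ and the operator $s^b\sigma_sy\sigma_s^{-1}$ define a triple over $\mathbb C[s]$. At $s=0$ it is $(0,\bigoplus\mathbb C[x]t^{d_i},\psi)\in Z$.

(3) Boundedness forces $\hbar(m)=0$, and then $c_{ij}(m)=0$, because all the weights are positive. ∎

## 5. Topology of the family

**Lemma 5.1.** *There is a proper continuous function $f:\mathcal M\to[0,\infty)$ with zero set $Z$, smooth off $Z$, such that $f(sm)=|s|f(m)$.*

*Proof.* Let $N$ be a compact neighbourhood of $Z$. We first claim that some neighbourhood $U$ of $Z$ satisfies $(0,1]U\subset N$.

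If not, there are $m_i\to z\in Z$ and $s_i\in(0,1]$ with $s_im_i\in\partial N$ and $[s_i,1]m_i\subset N$. Pass to a subsequence so that $s_i$ converges and $s_im_i\to m\in\partial N$. Since $Z$ is invariant and misses $\partial N$, we have $s_i\to0$. It follows that $[1,\infty)m\subset N$, contradicting Lemma 4.3(3).

The claim and Lemma 4.3(2) imply:

$(*)$ For every compact set $Q$ and every neighbourhood $N$ of $Z$, we have $sQ\subset N$ for all sufficiently small $s>0$.

Choose a smooth $S^1$-invariant function $\chi:\mathcal M\to[0,1]$ that vanishes near $Z$ and equals $1$ outside a compact set $Q$. Put
$$f(m)=\int_0^\infty\chi(sm)\,s^{-2}\,ds .$$
By $(*)$, the integrand vanishes for small $s$, locally uniformly in $m$. So $f$ is finite and continuous. It is homogeneous and vanishes on $Z$.

Off $Z$, $(*)$ shows that $sm\notin Q$ for large $s$, again locally uniformly. So $f$ is positive and smooth there.

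Finally, if $f(m)<A$, then $sm\in Q$ for some $s\ge1/A$. Thus $m$ lies in $(0,A]Q$, which is relatively compact by $(*)$. Hence $f$ is proper. ∎

**Proposition 5.2.** *There is a $\mu_n$-equivariant diffeomorphism $\mathcal M_0\to\mathcal M_1$, homotopic in $\mathcal M$ to the inclusion of $\mathcal M_0$. Moreover, $Z$ is an $S^1$-equivariant strong deformation retract of $\mathcal M_0$.*

*Proof.* The vector field generating the $\mathbb R_{>0}$-action is tangent to $\mathcal M_0$, and the derivative of $f$ along it is $f$. Since $\hbar$ is a submersion, $(f,\hbar)$ is a submersion along $\{f=1,\hbar=0\}$.

By compactness of $\{f=1\}$ and homogeneity, there is $\varepsilon>0$ such that $(f,\hbar)$ is a submersion wherever $|\hbar|<\varepsilon f^n$. This region contains $\{|\hbar|<2,\ f>A\}$ for large $A$.

A partition of unity now gives a real vector field $\xi$ on $\{|\hbar|<2\}$ with $d\hbar(\xi)=1$ everywhere and $df(\xi)=0$ where $f\ge A+1$. Average $\xi$ over $\mu_n$, which preserves $f$ and $\hbar$. The proper function $f$ is bounded on each trajectory. So the flow exists from $\hbar=0$ to $\hbar=1$ and back, and gives the required diffeomorphism.

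For the retraction, consider $\sum|c_{ij}|^2$ on $\mathcal M_0$. This function is real analytic and $S^1$-invariant, and its zero set $Z$ is compact. Take its downward gradient flow for an invariant metric. By Łojasiewicz's theorem [Ło], on a neighbourhood of $Z$ the flow extends continuously to time $\infty$ and retracts that neighbourhood onto $Z$.

This neighbourhood contains $\{f\le\varepsilon'\}$ for some $\varepsilon'>0$. First retract $\mathcal M_0$ onto $\{f\le\varepsilon'\}$ by positive real scaling, and then apply the gradient flow. Both steps are equivariant and fix $Z$ pointwise. ∎

## 6. The fibre over 1 is $X$

### Connections

Let $\hbar=1$. Conjugation by $g\in1+K_{-1}$ changes $f$ in (2) by $-\partial(g)/g$, which can be any element of $K_{-a-1}$. So we may take $y=\partial+\psi+c/x$.

In the basis $1,\dots,t^{a-1}$, the connection matrix has trace $(ac+\frac{a-1}2)/x$. Passing to a basis of $M$ changes the trace by $O(x^{-2})$, because $\deg\mathcal E=0$. The new trace is a polynomial. Therefore $y$ equals the Kac–Schwarz operator
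$$y_0=\partial+\psi-\frac{a-1}{2ax}.$$

The map $\operatorname{ad}y_0$ preserves $K$ and $E'$. It is injective on $E'$ by (1), and it equals $\partial$ on $K$. So the centralizer of $y_0$ in $E$ is $\mathbb C$. It follows that $\mathcal M_1$ is the set of degree zero $y_0$-stable lattices, and that distinct such lattices are non-isomorphic connections on $\mathbb A^1$. The conjugation to $y_0$ is unique, and its coefficients vary holomorphically in families.

Conversely, take a rank $a$ connection on $\mathbb A^1$ whose exponential factors at infinity are the $a$ branches of $\exp(-at^n/n)$. By the formal classification of connections, its completion is $(K,\partial+\psi+c/x)$ for some $c$. Multiplying by a power of $t$ makes the lattice have degree zero. Thus $\mathcal M_1$ is exactly the set of isomorphism classes of these connections.

### Stokes data

Write $x=|x|e^{2\pi i\theta/n}$ with $\theta\in\mathbb R$. For $j\in\mathbb Z/a$, let $t_j$ be the $a$-th root of $x$ satisfying
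$$t_j^n=|x|^{n/a}e^{2\pi i(\theta-j)/a}.$$
Fix branches of $t_j^{1/2}$. In the basis $1,\dots,t^{a-1}$, the model connection $y_0$ has the fundamental matrix $\Phi$ with columns
$$\varphi_j=e^{-at_j^n/n}\,\bigl(t_j^{(a-1)/2-m}\bigr)_{0\le m<a}.$$
The determinant of $\Phi$ is constant. As $|x|\to\infty$, the closer $\theta$ is to $j+a\mathbb Z$, the smaller $\varphi_j$ is. Ties occur only at $\theta\in\frac12\mathbb Z$, and two tied branches exchange order there.

Let $V$ be the $a$-dimensional space of entire horizontal sections of $M$. We use two classical theorems; see [BV] for both, and [Bo] for this form of the second.

- **Asymptotic existence (Hukuhara–Turrittin–Sibuya).** Near each direction, the formal identification of $M$ with the model is the asymptotic expansion of a holomorphic isomorphism of connections $H$ on a sector. Locally in a holomorphic family of constant formal type, $H$ can be chosen holomorphic in the parameters, with uniform asymptotics.
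- **Riemann–Hilbert correspondence (Deligne–Malgrange).** Our connections are classified by $V$ together with its flags of growth rates $F_\bullet(\theta)$. The possible data are the families of flags that are $n$-periodic in $\theta$, are locally constant away from ties, and satisfy the following condition. Near each tie, one decomposition of $V$ into lines indexed by the branches splits the flags on both sides in order of growth.

**Proposition 6.1.** *Let $\ell_j\subset V$ be the line of solutions of smallest growth in the direction $\theta=j$. Then $M\mapsto(\ell_j)$ is a biholomorphism $\mathcal M_1\to X$. It carries the action of $e^{2\pi i/n}$ to $\rho^a$.*

*Proof.* For $\theta\notin\frac12\mathbb Z$ and $1\le r\le a$, let $I_r(\theta)$ be the interval of the $r$ integers nearest to $\theta$. It indexes the $r$ smallest branches. We have $I_r(\theta)=I$ exactly when $\theta$ is within $\frac12$ of the midpoint of $I$.

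At a point of $\frac12\mathbb Z$, the indices $r$ for which $I_r$ changes all have the same parity. So the order of growth changes by disjoint adjacent transpositions. The splitting condition therefore says that, for $r<a$, the space $F_r$ changes exactly when $I_r$ does.

Put $V_{I_r(\theta)}=F_r(\theta)$. The Stokes data are then precisely the families of subspaces $V_I$, indexed by intervals with $1\le|I|\le a$, such that
$$\dim V_I=|I|,\qquad V_{I+n}=V_I,\qquad V_I\subset V_{I'}\ \text{ if } I\subset I',\qquad V_I\ne V_{I+1}\ \text{ if }|I|<a.$$
Induction on $|I|$ gives $V_I=\bigoplus_{j\in I}\ell_j$. Conversely, every point of $\mathrm{Conf}$ defines such a family. Hence $\mathcal M_1\to\mathrm{Conf}/\mathrm{PGL}_a=X$ is bijective.

The map is holomorphic by asymptotic existence with parameters. Its source is connected by Proposition 5.2. A holomorphic bijection between connected complex manifolds is a biholomorphism.

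For $s=e^{2\pi i/n}$, the connection $s\cdot M$ is the pullback of $M$ under $x\mapsto s^{-a}x$. This replaces $\ell_j$ by $\ell_{j-a}$, which is the action of $\rho^a$. ∎

*Proof of Theorem C(1) and (2).* Transport the circle action and the retraction on $\mathcal M_0$ through the $\mu_n$-equivariant diffeomorphisms $\mathcal M_0\cong\mathcal M_1\cong X$. Since $\gcd(k,n)=1$, the rotation $\rho$ is a power of $\rho^k$. ∎

## 7. The weight and perverse filtrations

Cohomology now has rational coefficients. For $2\le j\le a$, put
$$e_j=\int_{\mathbb P^1}c_j(\mathcal E)\in H^{2j-2}(\mathcal M).$$
By the homotopy in Proposition 5.2, $r^*(e_j|_J)=e_j|_X$.

On $J\times\mathbb P^1$, the bundle $\mathcal E$ is the pushforward of the universal sheaf rigidified at $\infty$. So the $e_j|_J$ are the classes of [OY, §1.1.1]. The degree of the sheaves is immaterial: twisting by $\infty$ changes only $c_1(\mathcal E)$.

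We use three known facts.

- **(F1)** The classes $e_2,\dots,e_a$ generate the ring $H^*(J)$ [OY, Theorem 1.1.2].
- **(F2)** We have $P_i\cdot P_j\subset P_{i+j}$ and $e_j\in P_j$. This is [OY, Theorem 1.1.5] together with its proof, which identifies $P$ with the Chern filtration.
- **(F3)** We have $P_{-1}=0$, $P_{2\delta}=H^*(J)$ and $\dim\mathrm{Gr}^P_j=\dim\mathrm{Gr}^P_{2\delta-j}$. The symmetry is relative hard Lefschetz for the family defining $P$ [MY].

**Proposition 7.1.** *The class $e_j|_X$ has Hodge type $(j,j)$. That is, it is the image of a generator under a morphism of mixed Hodge structures $\mathbb Q(-j)\to H^{2j-2}(X)$.*

*Proof.* We show that $\mathcal E$, as a topological bundle on $X\times\mathbb P^1$, has a clutching function that is algebraic in $X$.

*Step 1: normalized solutions.* Near a direction $\theta_0$, use the sectorial basis $w_i=H\varphi_i$ of $V$. Choose $v_j\in\ell_j$ equal to $w_j$ in the direction $\theta_0=j$. We claim that whenever $|\theta_0-j|<(a+1)/2$,
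$$v_j=w_j+\sum_i\lambda_iw_i,\tag{4}$$
where the sum is over branches strictly smaller than $j$ at $\theta_0$.

Indeed, take a generic $\theta$ in this range. If $|\theta-j|<a/2$, then $j$ is the $r$-th nearest integer to $\theta$ for some $r\le a$, and $\ell_j\subset V_{I_r(\theta)}$. Otherwise $j$ is the largest branch. In both cases $v_j$ grows no faster than branch $j$. Applying this on both sides of $\theta_0$ excludes all larger or tied branches from (4). The coefficient of $w_j$ is determined by the asymptotics of $v_j$ and is locally constant in $\theta_0$, so it equals $1$.

*Step 2: a frame at infinity.* Define an $a$-tuple $\Psi(\theta)$ of vectors in $V$, indexed by $\mathbb Z/a$, as follows. Its entry $j\bmod a$ equals $v_j$ for $|\theta-j|\le\frac a2-\frac14$. It moves linearly from $v_j$ to $v_{j+a}$ on $|\theta-j-\frac a2|\le\frac14$.

By (4), near each direction we have $\Psi=H\Phi S(\theta)$, where $S$ is unipotent and $\Phi S\Phi^{-1}\to1$ as $|x|\to\infty$. The convergence is locally uniform on $X$. In particular, $\Psi(\theta)$ is a basis of $V$ whose determinant is independent of $\theta$.

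Under $\theta\mapsto\theta+n$, both $\Phi$ and $\Psi$ are multiplied on the right by the same constant signed permutation matrix $D$. So $\Psi\Phi^{-1}$ is single-valued. It extends to a continuous frame of $\mathcal E$ over $X\times(\mathbb P^1\setminus0)$.

*Step 3: algebraicity.* Since $\det\Psi$ is constant in $\theta$, the cyclic minors of $(v_1,\dots,v_n)$ agree up to fixed signs. The homomorphism $T\to\mathbb G_m^n/\mathbb G_m$ given by the weights of the $p_r$ is an isomorphism, because $\gcd(a,n)=1$. So the locus in $\Pi$ where the $p_r$ have these fixed ratios maps isomorphically onto $X$.

Consequently, for $m\in X$,
$$A_m(\theta)=\Psi(0)^{-1}\Psi(\theta),\qquad 0\le\theta\le n,$$
is a piecewise linear path in $\mathrm{SL}_a$ from $1$ to $D$, whose coefficients are regular functions of $m$.

The horizontal sections $\Psi(0)$ give a frame of $\mathcal E$ over $X\times\mathbb A^1$. Up to a constant matrix, the clutching function between our two frames on $|x|=1$ is
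$$A_m(\theta)\cdot\Phi(\theta)^{-1}\Phi(0).$$
The second factor is a path from $1$ to $D^{-1}$ in the simply connected group $\mathrm{SL}_a$, and it is independent of $m$. Up to homotopy we may replace it by $A_{m_0}(\theta)^{-1}$ for a fixed $m_0\in X$.

The resulting clutching function $A_m(\theta)A_{m_0}(\theta)^{-1}$ is piecewise polynomial in $\theta$. Complexifying each subinterval gives a morphism of varieties
$$g:X\times Q\to\mathrm{SL}_a,$$
where $Q$ is a cycle of affine lines. Here $Q$ retracts onto the clutching circle, and $H^1(Q)=\mathbb Q(0)$.

*Step 4: Hodge type.* The $j$-th Chern class of the tautological bundle on the suspension of $\mathrm{SL}_a$ is the suspension of a primitive generator $\alpha_j\in H^{2j-1}(\mathrm{SL}_a)$. Hence $e_j$ is, up to sign, the component of $g^*\alpha_j$ in $H^{2j-2}(X)\otimes H^1(Q)$. The class $\alpha_j$ spans a copy of $\mathbb Q(-j)$ [De1, §9.1]. Pullback and the Künneth decomposition respect mixed Hodge structures, so the proposition follows. ∎

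*Proof of Theorem C(3).* By (F1) and Theorem C(2), the $e_j$ generate $H^*(X)$. By Proposition 7.1 and strictness of the weight filtration, $W_{2j}=W_{2j+1}$ is spanned by the monomials $e_{j_1}\cdots e_{j_m}$ with $j_1+\dots+j_m\le j$. By (F2),
$$W_{2j}\subset r^*P_j.\tag{5}$$

The cohomology of $X$ is concentrated in even degrees. Katz's theorem [HRV, Appendix] says that a polynomial point count equals the virtual Hodge polynomial. Apply it to $\Pi\cong X\times T$. With Corollary 3.1 and Poincaré duality, this gives
$$\sum_j\dim\mathrm{Gr}^W_{2j}H^*(X)\;q^{2\delta-j}=\frac1{[n]_q}\binom nk_q .$$

The right side is palindromic of degree $2\delta$. So $W_{2\bullet}$ has the same symmetry as $P_\bullet$ has by (F3). Therefore
$$\sum_{j=0}^{2\delta-1}\dim W_{2j}=\delta\cdot\dim H^*(X)=\sum_{j=0}^{2\delta-1}\dim P_j .$$
Every inclusion (5) is thus an equality. ∎

## References

- [Ac] P. Achar, *Perverse Sheaves and Applications to Representation Theory*, AMS, 2021.
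- [BBM] A. Beilinson, R. Bezrukavnikov, I. Mirković, *Tilting exercises*, Mosc. Math. J. 4 (2004).
- [BBMY] R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen, Z. Yun, *Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers*, arXiv:2209.14695.
- [Be] K. Behrend, *The Lefschetz trace formula for algebraic stacks*, Invent. Math. 112 (1993).
- [Bo] P. Boalch, *Topology of the Stokes phenomenon*, Proc. Sympos. Pure Math. 103.1 (2021).
- [Br] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).
- [BV] D. Babbitt, V. S. Varadarajan, *Local moduli for meromorphic differential equations*, Astérisque 169–170 (1989).
- [De1] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).
- [De2] P. Deligne, *Action du groupe des tresses sur une catégorie*, Invent. Math. 128 (1997).
- [GHMN] E. Gorsky, M. Hogancamp, A. Mellit, K. Nakagane, *Serre duality for Khovanov–Rozansky homology*, arXiv:1902.08281.
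- [GL] P. Galashin, T. Lam, *Positroids, knots, and q,t-Catalan numbers*, Duke Math. J. 173 (2024).
- [HRV] T. Hausel, F. Rodriguez-Villegas, *Mixed Hodge polynomials of character varieties*, with an appendix by N. Katz, Invent. Math. 174 (2008).
- [Ło] S. Łojasiewicz, *Une propriété topologique des sous-ensembles analytiques réels*, in *Les équations aux dérivées partielles*, CNRS, 1963.
- [MD] *Multiplicative decomposition theorem via deformation quantizations*, arXiv:2612.10076.
- [Mi] Y. Mizuno, *Rotation fixed points of undecorated braid varieties and fusion rings of affine Lie algebras*, arXiv:2610.02034.
- [MY] D. Maulik, Z. Yun, *Macdonald formula for curves with planar singularities*, J. Reine Angew. Math. 694 (2014).
- [OY] A. Oblomkov, Z. Yun, *The cohomology ring of certain compactified Jacobians*, arXiv:1710.05391.
- [Sh] V. Shende, *The weights of the tautological classes of character varieties*, IMRN (2017).
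- [STWZ] V. Shende, D. Treumann, H. Williams, E. Zaslow, *Cluster varieties from Legendrian knots*, Duke Math. J. 168 (2019).
- [STZ] V. Shende, D. Treumann, E. Zaslow, *Legendrian knots and constructible sheaves*, Invent. Math. 207 (2017).
- [YW] C. Yost-Wolff, *Point count of the top-dimensional open positroid variety*, arXiv:2602.15316.
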